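\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\E{\mathbb E}\def\PP{\mathbb P}
\def\bE{\mathbf E}\def\bP{\mathbf P}\def\bn{\mathbf n}\def\bp{\mathbf p}
\def\cE{\mathcal E}\def\cD{\mathcal D}\def\cL{\mathcal L}
\def\ve{\varepsilon}\def\vr{\varrho}\def\sse{\subseteq}
\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}\def\wid{\operatorname{wid}}

\begin{document}
\begin{center}
\LARGE\textbf{Disk limits with subpolynomial fluctuations for subcritical aggregation of round particles}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider an off-lattice dielectric-breakdown model in which disks of a fixed size attach to a planar cluster at a rate given by the power $\eta-1$ of the electric field, measured on the scale of one particle. Its formal continuum limit is that of the Hastings--Levitov model with parameter $\eta$, for which a phase transition is predicted at $\eta=1$. We prove, for every $\eta\in(-1,1)$, that a cluster grown from a disk of radius $R$ remains a disk to within $R^{o(1)}$ particle diameters. At $\eta=1$ the deviation is at least a power of $R$. Neither the noise nor the feedback is assumed to be weak. The proof represents the influence of a particle by a backward random walk, and uses invariance under rigid motions to show that this walk has no drift.
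\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
In Laplacian growth, the boundary of a cluster advances with normal speed $|\nabla G|^{\eta-1}$, where $G$ is the exterior Green function. The value $\eta=1$ corresponds to the Eden model and $\eta=2$ to diffusion-limited aggregation (DLA). Hastings and Levitov \cite{HL} predicted that particle models of this growth have a phase transition at $\eta=1$, below which the disk is stable.

Norris, Silvestri and Turner \cite{NST1} proved this stability for aggregate Loewner evolution, ALE$(\eta)$. They pointed out two limitations. The particles are distorted by a conformal map. Moreover, the field has to be averaged over polynomially many particles, so that each particle sees an almost deterministic environment.

This paper treats a model which has neither feature. Its particles are disks of one size, and each responds to the field in its own neighbourhood. The attachment rates then vary by factors of order one along the boundary, and their law is unknown. We show nevertheless that the fluctuation exponent is zero throughout the subcritical Hastings--Levitov range $0\le\eta<1$, and that it is positive at $\eta=1$.

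\subsection{Description of the model}
Write $B(x,r)$ for the closed disk with centre $x$ and radius $r$, and set $B_x=B(x,1)$. A \emph{cluster} is a compact connected union of disks $B_x$. Given a cluster $K$, let $G_K$ be the Green function of the unbounded component of $\C\setminus K$, with $G_K(z)=\log|z|+O(1)$ at $\infty$, extended by zero. Fix any radial probability density $\rho$ which is comparable to $(1+|x|)^{-5}$, and set
\[
a(x)=\exp\Big(-\frac1{1-|x|^2}\Big)1_{\{|x|<1\}},\qquad a_K=a*1_K.
\]
The \emph{disk aggregation process} with parameter $\eta$ is the Markov chain $(K_t)$ which starts from $K_0=B(0,R)$ and jumps from $K$ to $K\cup B_x$ at rate
\begin{equation}\label{model}
a_K(x)\,(\rho*G_K)(x)^{\eta-1}\,dx.
\end{equation}
The first factor is a weighted overlap, which vanishes unless the new particle meets the cluster. The quantity $\rho*G_K(x)$ measures the field near $x$. Neither kernel depends on $R$.

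This is an off-lattice form of the dielectric-breakdown model \cite{NPW}, whose customary exponent is our $\eta-1$. For $\eta=1$ it is a variant of the continuum Eden model of Deijfen \cite{De}.

\subsection{Review of related work}
For the Hastings--Levitov model HL$(0)$, the disk limit is due to Norris and Turner \cite{NT} and the Gaussian fluctuations to Silvestri \cite{Si}. Regularization of the field was studied in \cite{JST}, and ALE was introduced in \cite{STV}.

The work closest to ours is \cite{NST1}, together with its extension \cite{NST2} to regularized HL$(\alpha)$. There the particles have capacity $c$, and so have size $c^{1/2}$, and the field is read at distance $\sigma$ from the boundary. For $\eta<1$, the disk limit is proved when $\sigma\ge c^{1/2-\ve}$, with an error of order $c^{1/2-\ve}+c^{1-\ve}/\sigma^2$. Gaussian fluctuations are obtained when $\sigma\ge c^{1/4-\ve}$. The case $\sigma\asymp c^{1/2}$ is posed in \cite{NST1} as an open problem.

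For undistorted particles with $\eta>1$, the known results include growth bounds \cite{LS} and the exclusion of certain shapes \cite{DJ}. Internal DLA has subpolynomial fluctuations \cite{AG,JLS}, but the proofs use its abelian property and exact harmonic martingales, which are not available for \eqref{model}. Quantitative homogenization of local fronts \cite{AC,FI} gives errors which are positive powers of the size. We know of no earlier subpolynomial bound for an external aggregation model with nonlinear feedback at the particle scale.

\subsection{Statement of results}
Define the width of a cluster by
\[
\wid(K)=\max\{|z|:z\in K\}-\inf\{|z|:z\notin K\}.
\]

\begin{theorem}\label{main}
Let $\eta\in(-1,1)$, $\Lambda>1$, $\ve>0$ and $m\in\mathbb N$ be given. For all sufficiently large $R$, with probability exceeding $1-R^{-m}$, we have
\[
\wid(K_t)\le R^\ve\qquad\text{for all $t$ such that }K_t\sse B(0,\Lambda R).
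\]
\end{theorem}

To compare with \cite{NST1}, set $c=R^{-2}$ and let $\Phi_t$ be the exterior conformal map of $K_t/R$. The real part of $\log(\Phi_t(z)/z)$ has oscillation $O(R^{\ve-1})$, and harmonic conjugation costs a logarithm. Hence
\[
|\Phi_t(z)-\Phi_t'(\infty)z|\le c^{1/2-\ve}\qquad\text{for all }|z|\ge1+c^{1/2}.
\]
This holds with regularization at scale $c^{1/2}$, and the exponent is that of a single particle.

The upper limit on $\eta$ is sharp.

\begin{theorem}\label{eden}
Let $\eta=1$. There is $\nu>0$ such that, with probability tending to $1$ as $R\to\infty$, we have $\wid(K_t)\ge R^\nu$ at some time when $K_t\sse B(0,3R)$.
\end{theorem}

\subsection{Remarks on context and scope of results}
The two theorems establish a roughening transition at the predicted point. We prove nothing for $\eta>1$, and we do not identify the limit law of the fluctuations. We also do not settle the case $\sigma\asymp c^{1/2}$ for ALE itself, because our argument uses the fact that, for $\eta\le1$, the rates \eqref{model} increase with $K$. The polynomial tail of $\rho$ serves to bound the rates in fjords. The condition $\eta>-1$ is essential only in the preliminary estimate of Proposition \ref{speed}.

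Several ingredients are borrowed. Martingale concentration for passage times goes back to Kesten \cite{Ke}. The control of variances by the Green function of a linearized equation is familiar from \cite{NS,GO}. Appendix \ref{appB} uses doubling of variables with a concave modulus, as in \cite{IL,KNV}. Theorem \ref{eden} adapts the argument of Newman and Piza \cite{NP}, in the coupling form of \cite{Ch}.

The main new step is Section \ref{secward}. It shows that the linearized dynamics has no large-scale drift, without any mixing property or invariant measure for the microscopic boundary.

\subsection{Organisation of the paper}
Section \ref{secdual} introduces the dual walk and outlines the proof. Section \ref{secreg} states the regularity estimates for the boundary. In Section \ref{secjump} we compare the dual walk with a Cauchy process having bounded drift, and in Section \ref{secward} we remove the drift. Theorem \ref{main} is proved in Section \ref{secdisk} and Theorem \ref{eden} in Section \ref{seceden}. The appendices contain the barrier arguments and the potential theory.

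\section{The dual walk and overview of the proof of Theorem \ref{main}}\label{secdual}
\subsection{Conventions}
Set $\beta=1-\eta\in[0,2)$. Constants $C<\infty$ and exponents $\nu>0$ may change from line to line. Given a large parameter $n$, an event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-m})$ for every $m$. We write $X\prec Y$, or $X=O_\prec(Y)$, if for each $\ve>0$ we have $|X|\le n^\ve Y$ w.o.p., simultaneously for all points and times under consideration. A dot between complex numbers denotes the scalar product in $\mathbb R^2$.

After a linear change of time we may use the rates
\[
\lambda_K=v^{-1}a_Kg_K^{-\beta},\qquad g_K=\max\{\rho*u_K,R^{-3}\},\qquad u_K=RG_K,
\]
where $v$ is the speed in Proposition \ref{speed}. We abbreviate $\lambda_{K_t}$ to $\lambda_t$, and so on.

The truncation in $g_K$ has no effect while $K\sse B(0,CR)$. Nor does it affect our local arguments, in which every value of $g$ that matters is at least $R^{-2}/C$. It bounds the rates by a power of $R$. Hence the time to cover a point of $B(0,CR)$, and the size of the cluster and the number of attachments up to that time or any polynomial time, have moments bounded by powers of $R$. This allows us to discard the complements of w.o.p.\ events inside expectations.

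A \emph{frame} is a choice of origin and axes in the plane, of an origin of time, and of a constant factor of order one in $u$. The unit of time is adjusted so that the formula for $\lambda$ is unchanged.

We use three standard facts; see \cite{GM,Fr}.
\begin{itemize}
\item \emph{Beurling's estimate.} Brownian motion started within distance $d$ of a continuum of diameter at least $\ell$ travels distance $\ell$ without hitting it with probability at most $C\sqrt{d/\ell}$.
\item \emph{The cone estimate.} Suppose that $K$ contains all $w\in B(z,\ell)$ with $\im(w-z)\le-d-\kappa|w-z|$, where $d\ge1$ and $\kappa\log\ell\le1$. Start Brownian motion at $w$ and kill it on $K\cup\partial B(z,\ell)$. It reaches $\partial B(z,\ell)$ with probability at most $C(d+|w-z|)/\ell$, and reaches $B(z,d)$ with probability at most $Cd/|w-z|$. This follows by opening the cone with a power $1+O(\kappa)$.
\item \emph{Freedman's inequality.} A martingale $M$ with $M_0=0$ and jumps bounded by $J$ satisfies $\PP(\sup|M|\ge x,\ \langle M\rangle_\infty\le V)\le2\exp(-x^2/(2V+2Jx))$.
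\end{itemize}

\subsection{Clocks and the dual walk}
If $K\sse K'$ then $\lambda_K\le\lambda_{K'}$. So the construction of the process by thinning a space-time Poisson process preserves inclusion. So does the following \emph{clock construction}. Take a Poisson process of marks $(x,\tau)$ on $\C\times(0,\infty)$ with Lebesgue intensity, and add $B_x$ at the time $T_x$ for which
\begin{equation}\label{clock}
\int_0^{T_x}\lambda_t(x)\,dt=\tau.
\end{equation}
At any fixed time, the unused parts of the marks form a fresh Poisson process.

Call $x$ a \emph{particle} if adding $B_x$ changes the cluster. Write $T(z)$ for the time at which the point $z$ is covered. The \emph{front} is
\[
\Gamma_t=\{x:\lambda_{t-}(x)>0,\ B_x\not\sse K_{t-}\}.
\]

Given the growth process, the \emph{dual walk} starts from a point $x\in\Gamma_t$ and runs backwards in time. If it is at $x$ when it reaches the attachment time of a particle $y$, then it jumps to $y$ with probability
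\[
p(x,y)=1-\frac{\lambda_{T_y-}(x)}{\lambda_{T_y}(x)}.
\]
It always remains on the front. We write $\bP$ and $\bE$ for its law given the growth process.

Suppose the dynamics depends on a parameter. Denote derivatives in that parameter by a dot, with $\dot\lambda$ computed at fixed attachment times. On differentiating \eqref{clock}, we find
\begin{equation}\label{lin}
\dot T_x=\sum_{y:T_y<T_x}\frac{\lambda_{T_y}(x)-\lambda_{T_y-}(x)}{\lambda_{T_x-}(x)}\,\dot T_y-\frac1{\lambda_{T_x-}(x)}\int_0^{T_x}\dot\lambda_t(x)\,dt.
\end{equation}
The coefficient of $\dot T_y$ is the probability that the walk from $(x,T_x)$ makes its first jump to $y$.

We will use two perturbations: varying the time at which an extra particle is inserted, and moving the cluster rigidly at one instant. In both cases, over compact ranges of time and parameter, only finitely many marks can be used. Since $\lambda_t(x)$ increases with $t$, each $T_x$ is a locally Lipschitz function of the parameter and the earlier attachment times. For a fixed parameter there are almost surely no ties or tangencies. So the times are absolutely continuous in the parameter, and \eqref{lin} holds almost everywhere.

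\subsection{Overview of the proof}
By \eqref{lin}, the influence of a particle $y$ on $T(z)$ is the probability that the dual walk from $z$ visits $y$. We will show that this probability is $O_\prec(1/|z-y|)$. The martingale variance of $T(z)$ is then a harmonic sum, and the theorem follows by rotational symmetry.

For $\beta>0$, the long jumps of the walk are those of a Cauchy process, which has the required decay. The difficulty is with the short jumps, which see the rough microscopic boundary. They could produce a drift of order one. Such a drift has the same scaling as the Cauchy process, and it could focus the walk.

We first show that the drift is bounded. We then move the cluster rigidly relative to the unused marks, which does not change the law of the process. Translations give a bounded harmonic function for the walk, whose mean is the outward normal. Rotations show that the lateral displacement of the walk, weighted by this function, has mean zero. So the drift cannot stay close to any positive upper bound, and every such bound can be improved.

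\section{Regularity of the front}\label{secreg}
Let $\vr(t)$ solve $d\vr/dt=(\vr/R)^\beta$ with $\vr(0)=R$, and let $t_*$ be the time at which $\vr=4\Lambda R$. Statements about the process started from $B(0,R)$ refer to times $t\le t_*$. The following rough shape theorem is proved in Appendix \ref{appA}.

\begin{proposition}\label{shape}
There is $\nu_1>0$ such that, for each $\ve>0$, w.o.p., for all $t$,
\[
B(0,\vr(t)-D_t)\sse K_t\sse B(0,\vr(t)+D_t),\qquad D_t=C(R^\ve+t)^{1-\nu_1}.
\]
\end{proposition}

Fix $\delta>0$, small compared with $\nu_1$ and with the exponent $\nu_0$ in Proposition \ref{speed}. For $r\le R$, set
\[
\Delta=r^{1-\delta},\qquad\hat r=r^{1+\delta/2},\qquad L=r^{1+\delta}.
\]
Given a frame, let $\cE(r)$ be the event that, for all $|t|\le r$,
\begin{gather*}
B(0,L)\cap\{\im z\le t-\Delta\}\sse K_t\cap B(0,L)\sse\{\im z\le t+\Delta\},\\
|u_t(z)-(\im z-t)_+|\le\Delta(1+|z|^2/L^2)\quad\text{for all }z\in\C.
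\end{gather*}
Flatness at one scale implies flatness at smaller scales. This is proved in Appendix \ref{appB}.

\begin{proposition}\label{flat}
Let $\ve>0$ and $d\in[r^\ve,r^{1/100}]$. Uniformly in the frame and in the cluster at time $-r$, w.o.p.\ in $r$, either $\cE(r)$ fails or
\begin{align}
|\im(z-z')-(t-t')|&\le d^{3/2}+d^{-9\delta}(|z-z'|+|t-t'|),\label{mod1}\\
|u_t(w)-(\im(w-z))_+|&\le d^{3/2}+d^{-9\delta}|w-z|\label{mod2}
\end{align}
for all $t,t'\in[-r/2,r]$, all $z\in\Gamma_t$ and $z'\in\Gamma_{t'}$ in $B(0,L/3)$, and all $w\in B(0,L/2)$.
\end{proposition}

Set $r'=d^2$, and let $z\in\Gamma_t\cap B(0,L/4)$ with $-r/2\le t\le r-2r'$. Using \eqref{mod1}, \eqref{mod2} and, outside $B(0,L/2)$, the definition of $\cE(r)$, we obtain:
\begin{equation}\label{child}
\text{$\cE(r')$ holds in the frame translated to the space-time origin $(z+ir',t+r')$.}
\end{equation}

We will work in two settings.

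In the \emph{local setting}, the large parameter is $n=r$, and the process starts at time $-r$ from an arbitrary cluster. All assertions are made on $\cE(r)$, for times in $[0,r]$ and points of $B(0,L/4)$. The lateral coordinate is $\xi=\re z$, and we put $[\xi]=|\xi|$.

In the \emph{global setting}, $n=R$ and $K_0=B(0,R)$. Durations are measured by increments of $\vr(t)$, and lateral displacements by $-\vr(t)\,d\arg z$. On a time interval of duration at most $R^{1-\alpha}$, where $\alpha>0$, we freeze the radius at a value $\vr_0$ and take $u=\vr_0G$ and $\xi=-\vr_0\arg z$. The resulting factors $1+O(R^{-\alpha})$ will be absorbed in error terms. We write $[\xi]=2\vr_0|\sin(\xi/2\vr_0)|$ for the chord length.

In both settings the following holds.
\begin{quote}
\textbf{(F)} For each $\ve>0$ there is $\nu>0$ such that, w.o.p., \eqref{mod1} and \eqref{mod2} hold with $n^\ve$ and $n^{-\nu}$ in place of $d^{3/2}$ and $d^{-9\delta}$. In the global setting, imaginary parts are replaced by differences of moduli, and $|w-z|\le R^{1-\ve}$.
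\end{quote}
To see this globally, take $t\ge t'$ and set $r=t^{1-\nu_1/2}$. If $t\le R^{\ve/2}$, or if the space-time separation exceeds $r/2$, use Proposition \ref{shape}. Otherwise, that proposition and the maximum principle give $\cE(r)$ in the frames tangent to the circle of radius $\vr(t)$, because $D_t\ll r^{1-\delta}$ and $r^{1+3\delta}\ll R$. Then apply Proposition \ref{flat} on a polynomial net of such frames.

By (F), a point stays on the front for a time $\prec1$, and $1/g_t\prec1$ on the front. So particles arrive at rate $\prec1$ per unit of lateral length. Poisson domination then gives, for all lateral intervals $I$ and time intervals $J$,
\begin{equation}\label{count}
\#\{\text{particles }y:\xi_y\in I,\ T_y\in J\}\prec1+|I||J|.
\end{equation}
For the same reason, w.o.p.\ every particle has $a_K(y)\ge e^{-\log^2n}$ when it attaches.

\section{Estimation of the jumps of the dual walk}\label{secjump}
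From here until Section \ref{seceden} we assume $\beta>0$. In the local setting we use the \emph{$r$-walk}. This is the dual walk started in $B(0,L/10)$, with jumps longer than $\hat r$ suppressed, and stopped on leaving $B(0,L/5)$.

\subsection{Jump probabilities}
Write $f_y=u_{T_y-}-u_{T_y}$ for the drop in potential caused by the particle $y$. The next lemma is proved in Appendix \ref{appC}.

\begin{lemma}\label{kernel}
In either setting $p(x,y)\prec(1+|x-y|)^{-2}$. Moreover, for each $\alpha>0$, there are $\nu>0$ and weights $0\le c_y\prec1$ such that, w.o.p.,
\begin{align}
p(x,y)&=\frac{\beta\,(c_y+O(n^{-\nu}))}{\pi|x-y|^2}&&\text{if }|x-y|\ge n^\alpha,\label{ka}\\
f_y(w)&=\frac{(c_y+O(n^{-\nu}))\,u_{T_y}(w)}{\pi|w-y|^2}&&\text{if }n^\alpha\le u_{T_y}(w)\le n^{1-\alpha},\label{kb}\\
\sum_{\xi_y\in I,\,T_y\in J}c_y&=|I||J|(1+O(n^{-\nu}))&&\text{if }|I|,|J|\ge n^\alpha.\label{kc}
\end{align}
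In the local setting the distances from $y$ are at most $\hat r$. In the global setting $c_y$ is $2\pi\vr_0^2$ times the increment in the logarithm of the capacity.
\end{lemma}

\begin{lemma}\label{crude}
During a time $s\ge1$, the expected number of jumps of length at least $\ell\ge0$ is $\prec s/(1+\ell)$. In particular, the sum of the lengths of all jumps has mean $\prec s$, and the sum of the squares of the lengths not exceeding $\ell\ge1$ has mean $\prec s\ell$.
\end{lemma}
\begin{proof}
Let $m=n^\ve$ bound the implicit factors in \eqref{count} and in the first estimate of Lemma \ref{kernel}. In a time interval of length $m^{-4}$, at most $3m$ particles attach within lateral distance $m^4$ of the starting point. So, before its first jump longer than $m^2$, the walk jumps at most $3m$ times and moves at most $3m^3$. The probability of such a long jump in the interval is therefore $O(m^{-2})$. By the Markov property, the expected number of jumps in the interval is $O(m)$. Hence the expected number in unit time is $\prec1$.

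From any one position $x$, the sum of $p(x,y)$ over the particles of a unit time interval with $|x-y|\ge\ell$ is $\prec1/(1+\ell)$. Apply this bound initially and after each jump.
\end{proof}

Write $\zeta$ for the lateral displacement of a jump, and set $k(\zeta)=\beta/(\pi[\zeta]^2)$.

\begin{lemma}\label{long}
Let $s,\ell_1\ge n^\alpha$ and $\ell_2\ge\ell_1$, with $\ell_2\le\hat r$ in the local setting. Let $\phi$ be $1$-Lipschitz with $\phi(0)=0$. Then, summing over the jumps made in time $s$ which have length in $(\ell_1,\ell_2]$,
\[
\bE\sum\phi(\zeta)=s\int_{\ell_1<[\zeta]\le\ell_2}\phi(\zeta)k(\zeta)\,d\zeta+O(sn^{-\nu}).
\]
\end{lemma}
\begin{proof}
Divide the time into intervals of length about $s_0=n^{\alpha/2}$. In each interval, stop the walk once it has moved by $n^{3\alpha/4}$. By Lemma \ref{crude} this has probability $\prec n^{-\alpha/4}$, and the subsequent jumps contribute $\prec s_0$ in conditional mean.

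Before this stopping time, apply \eqref{ka}, replacing the position of the walk by its initial value. By (F), distances may be replaced by $[\zeta]$, with relative error $O(n^{-\nu})$. Group the particles into lateral intervals of length $s_0$ and apply \eqref{kc}. The absolute sums involved are $\prec s_0$, so the error is $O(s_0n^{-\nu})$.

Finally, the $r$-walk leaves its window with probability $\prec r^{-\delta}$, which gives an error of the allowed size.
\end{proof}

\subsection{A bound on the drift}
Define the drift $V_r(x,t)$ as the expected sum of the lateral displacements of the jumps of length at most $\hat r$ made in time $r$ by the walk from $(x,t)$.

We need a second functional, which measures sensitivity to the positions of particles. Suppose that the part $K_{t_0}$ of $K_t$ is moved with velocity field $\chi$. Hadamard's variational formula gives
\begin{equation}\label{had}
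\dot\lambda_t(x)=\lambda_t(x)\int_{\partial K_t\cap K_{t_0}}\chi^\perp dm_{t,x},\qquad
m_{t,x}(dz)=\frac{a(x-z)|dz|}{a_{K_t}(x)}+\beta\frac{|\nabla u_t(z)|\,\omega_{t,x}(dz)}{g_t(x)}.
\end{equation}
Here $\chi^\perp$ is the outward normal component, and $\omega_{t,x}$ is harmonic measure averaged over starting points off $K_t$ with density $\rho(x-\cdot)$. The second term is omitted when $g$ is truncated. For a particle $y$, set
\[
w_\ell(y)=\frac1{\lambda_{T_y-}(y)}\int^{T_y}\lambda_t(y)\int_{|z-y|\le\ell}(t-T(z))\,m_{t,y}(dz)\,dt.
\]
For $1\le\ell\le\ell'$, with $\ell'\le r$ in the local setting, we have
\begin{equation}\label{wb}
w_\ell(y)\prec1,\qquad w_{\ell'}(y)-w_\ell(y)\prec1/\ell.
\end{equation}

Indeed, the range of $t$, the ages $t-T(z)$ and $1/g$ are all $\prec1$. Each boundary point lies on a unit disk contained in $K_t$, so $|\nabla u_t|\prec1$ there. The cone estimate gives $\omega_{t,y}(|z-y|>\ell)\prec1/\ell$. For the first term of $m_{t,y}$, apply the divergence theorem to the gradient of half the squared distance to the set of centres. That field has modulus at most $1$ and divergence at most $2$ in $K$, so
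\[
\int_{\partial K}a(y-z)|dz|\le\int_K(2a+|\nabla a|)(y-z)\,dz\le Ca_K(y)\log^2(C/a_K(y)).
\]
Both $a_{K_t}$ and $\lambda_t/a_{K_t}$ increase with $t$, so the lower bound on $a_K(y)$ at attachment completes the proof of \eqref{wb}.

Let $W_r(x,t)$ be the expected sum of $w_r(y)$ over the particles $y$ to which the walk jumps in time $r$. The bounds so far give $|V_r|+W_r\prec r$. It is essential to remove the subpolynomial factor.

\begin{proposition}\label{bounded}
There is a constant $C_*$ such that, for each $\alpha\in(0,1/2]$, in the global setting, w.o.p.,
\[
|V_r(x,t)|+W_r(x,t)\le C_*r\qquad\text{for $r=R^\alpha$, all $t\ge2r$ and all $x\in\Gamma_t$.}
\]
\end{proposition}
\begin{proof}
Given a frame, let $\mathcal B(r,M)$ be the event that $\cE(r)$ holds and that the $r$-walk from $(x,r)$ has $|V_r|+W_r>Mr$ for some $x\in\Gamma_r\cap B(0,2r)$. Let $M(r)$ be the least $M$ for which this event has probability at most $r^{-200}$, for all $R\ge r$, all frames and all clusters at time $-r$. By Lemma \ref{crude} and \eqref{wb}, $M(r)\le r$ for large $r$. We claim that, for large $r$,
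\begin{equation}\label{rec}
M(r)\le M(r')+r^{-\nu},\qquad r'=r^{1/50}.
\end{equation}

Divide $[0,r]$ into slabs of duration $r'$. For a slab $[t,t+r']$, consider the frames \eqref{child} obtained from time $t-r'$, taking for $z$ the highest point of the cluster in the window on each line $\re z\in\mathbb Z$. Call the slab bad if $\mathcal B(r',M(r'))$ occurs in one of these frames. Given the past at time $t-r'$, this has probability at most $r^2(r')^{-200}=r^{-2}$. Treating odd and even slabs separately, we see that w.o.p.\ at most $\log r$ slabs are bad. These, and one incomplete slab, contribute $\prec r'$.

By Proposition \ref{flat} with $d=r^{1/100}$, the events $\cE(r')$ all hold. In a good slab, couple the $r$-walk with the $r'$-walk of the nearest frame. They agree until there is a jump longer than $(r')^{1+\delta/2}$ or an exit from the small window. This has probability $\prec(r')^{-\delta/2}$, and the rest of the slab then contributes $\prec r'$.

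By Lemma \ref{long} and symmetry, the jumps longer than $(r')^{1+\delta/2}$ contribute $O(r^{1-\nu})$ to $V_r$ in total. By \eqref{wb}, replacing $w_{r'}$ by $w_r$ costs $\prec r/r'$. Exit from the large window costs $\prec r^{1-\delta}$. This proves \eqref{rec}, so $M(r)$ is bounded as $r\to\infty$.

In the global setting, take $r'=R^{\alpha/200}$. By the proof of (F) and by \eqref{child}, the events $\cE(r')$ hold w.o.p.\ all along the front, in frames determined at their initial times. The same argument then applies. It needs only that the number of bad slabs is at most $\log R$, and for this it suffices to count frames within distance $r^{3/2}$ of the starting point, since the walk goes further with probability $\prec r^{-1/2}$. A union bound over a net of starting points finishes the proof.
\end{proof}

\subsection{Comparison with a Cauchy process}
From now on we work in the global setting. Call $b>0$ \emph{admissible} if, for each $\alpha\in(0,1/2]$, w.o.p.\ $|V_r|\le br$ under the conditions of Proposition \ref{bounded}. Thus $C_*$ is admissible.

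Let $b\le C_*$ be admissible, and divide time into slabs of duration $r_0=R^\alpha$. The \emph{deficit} of the walk is
\[
\cD=\sum_j(br_0-V_{r_0}(X_j,t_j)).
\]
The sum is over the complete slabs which the walk crosses, omitting the first two slabs of the process, and $(X_j,t_j)$ is its point of entry. Each term lies in $[0,2br_0]$.

Let $\cL$ and $P_s$ be the generator and semigroup of the Cauchy process on the circle with jump density $k$. Write $\xi_s$ for the lateral position of the walk after duration $s$.

\begin{lemma}\label{ito}
Let $\ell\ge r_0^2$ and $r_0^2\le s\le R^{1-\alpha}$. W.o.p., for all starting points and all functions $f$ on the circle with $|f^{(j)}|\le\ell^{-j}$ for $j=1,2,3$,
\begin{equation}\label{cau}
|\bE f(\xi_s)-P_sf(\xi_0+bs)|\le(\bE\cD+sR^{-\nu})/\ell.
\end{equation}
Moreover, for a constant $C$ which does not depend on $\alpha$ or $b$,
\begin{equation}\label{exit}
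\bP\Big(\sup_{s'\le s}|\xi_{s'}-\xi_0|\ge\ell\Big)\le Cs/\ell.
\end{equation}
\end{lemma}
\begin{proof}
Over one slab, write the increment of $f$ as a sum over jumps of $f(\xi+\zeta)-f(\xi)$. Replacing $\xi$ by $\xi_0$ in a term costs at most $|\zeta||\xi-\xi_0|/\ell^2$. By Lemma \ref{crude} and the Markov property, the total cost has mean $\prec r_0^2/\ell^2$. Expand to first order for jumps of length at most $\hat r_0$, at cost $\prec r_0\hat r_0/\ell^2$, and use Lemma \ref{long} for the others. We obtain
\begin{equation}\label{one}
\bE f(\xi_{r_0})-f(\xi_0)=V_{r_0}f'(\xi_0)+r_0\cL f(\xi_0)+O(r_0R^{-\nu}/\ell).
\end{equation}
Apply this in successive slabs to $P_{s'}f(\cdot+bs')$, where $s'$ is the time remaining. The second time derivative of this function is $O(\ell^{-2}\log R)$. Omitted slabs cost $\prec r_0/\ell$. Summation gives \eqref{cau}.

Next take $f\ge0$ vanishing near $\xi_0$ and equal to $1$ beyond distance $\ell/2$, so that $|\cL f|\le C/\ell$. By \eqref{one} and optional stopping, the walk is beyond distance $\ell/2$ at the end of some slab with probability at most $Cs/\ell$. After reaching distance $\ell$, it stays beyond $\ell/2$ until the slab ends with probability at least $1/2$, by Lemma \ref{crude}. This proves \eqref{exit}.
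\end{proof}

\section{Vanishing of the drift}\label{secward}
Let $b\le C_*$ be admissible and let $\alpha\in(0,1/2]$. We use the scales
\[
r_0=R^{\alpha/20},\qquad r=R^{\alpha/2},\qquad H=rR^{-\ve}.
\]
Here $\ve$ is small compared with the exponents $\nu$ which Sections \ref{secreg} and \ref{secjump} provide for lengths exceeding $r_0$. Deficits are computed with slabs of duration $r_0$. Constants $C$ in this section do not depend on $\alpha$ or $b$.

\subsection{Identities from rigid motions}
Fix a time greater than $r$ and relabel it as $0$. Write $\E_0$ for expectation given the past at that time. By Markov's inequality, w.o.p.\ the conditional probability that any of our estimates fails is at most the square root of the unconditional probability. Statements about $\E_0$ are made on this event.

Let $\chi$ be the velocity field of a translation or rotation at unit rate. At a time $t_0\in[0,H]$, move the cluster by the rigid motion $e^{\epsilon\chi}$, and continue with the same unused marks. With derivatives taken at $\epsilon=0$, set
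\[
\psi_\chi(y)=-\frac1H\int_0^H\dot T_y\,dt_0.
\]
By \eqref{lin} and \eqref{had}, $\psi_\chi$ is the expected sum along the dual walk of
\[
k_\chi(y)=\frac1{H\lambda_{T_y-}(y)}\int^{T_y}\lambda_t(y)\int\big|[0,H]\cap[T(z),t]\big|\,\chi^\perp(z)\,m_{t,y}(dz)\,dt.
\]
This vanishes unless $T_y\in[0,2H]$, since ages are $\prec1$. For translations, it has the form $\chi\cdot\mathbf k(y)$ with $|\mathbf k(y)|\le w_\infty(y)/H$. For rotations, \eqref{wb} gives $k_\chi(y)=\chi(y)\cdot\mathbf k(y)+O_\prec(1/H)$.

For $t\ge2H$, let $\bp(x,t)$ be the expected sum of $\mathbf k$ along the walk from $(x,t)$, and write $\bp(y)=\bp(y,T_y)$. Then $\bp$ is a martingale along the walk down to time $2H$. By Proposition \ref{bounded} and \eqref{wb},
\begin{equation}\label{pb}
|\bp|\le C.
\end{equation}
Let $X$ be the position of the walk at time $2H$, and write $\bp(X)=\bp(X,2H)$. For translations, $\psi_\chi=\chi\cdot\bp$. For rotations, Lemma \ref{crude} gives
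\begin{equation}\label{rot}
\psi_\chi(y)=\bE_y[\chi(X)\cdot\bp(X)]+O_\prec(H).
\end{equation}

Given $\xi$ and $t\in[2H,2r]$, let $\bn(\xi)$ be the outward radial unit vector. Let $w$ be the point on the corresponding ray at distance $t+2H$ beyond the outermost point of the cluster at time $0$. Set
\[
J=[t,t+H],\qquad\mu_{\xi,t}=\frac1H\sum_{T_y\in J}f_y(w)\,\delta_y.
\]
By (F), at each time $s\in J$ we have $u_s(w)=(t+2H-s)(1+O(R^{-\nu}))$ and $\nabla u_s(w)=\bn(\xi)+O(R^{-\nu})$. Together with \eqref{kb}, this gives
\begin{equation}\label{mu}
|\mu_{\xi,t}|=1+O(R^{-\nu}),\quad\int|y-w|\,d\mu_{\xi,t}\prec H,\quad\int\mu_{\xi,t}(\{y\})\,d\xi=\frac{c_y+O(R^{-\nu})}H.
\end{equation}

\begin{lemma}\label{ward}
For $\mu=\mu_{\xi,t}$ we have
\begin{align}
\E_0\int\bp\,d\mu&=\bn(\xi)+O(R^{-\nu}),\label{w1}\\
\E_0\bE_\mu[i(X-w)\cdot\bp(X)]&=o(r).\label{w2}
\end{align}
\end{lemma}
\begin{proof}
Fix $t_0$, let $u^\epsilon$ be the potential of the perturbed process, and set
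\[
F(\epsilon)=\int_Ju_s^\epsilon(e^{\epsilon\chi}w)\,ds.
\]
Moving the cluster and $w$ together is the same as moving the unused marks the opposite way. That motion preserves their law. So, given the past at time $t_0$, the process $F$ is stationary in $\epsilon$. It is also absolutely continuous.

The derivative $F'(0)$ has second moment bounded by a power of $R$. This follows from \eqref{lin} and the estimate of $m_{t,y}$ above, using the truncation of $g$, the bound $|\nabla u|\le CR$, and polynomial moments for the number of particles and for $\log(1/a_K)$ at their attachment. Stationarity now gives $\E_0F'(0)=0$.

W.o.p.\ the boundary of $K_{t_0}$ is covered before time $2H$, and then
\[
F'(0)=\sum_{T_y\in J}f_y(w)\dot T_y+\int_J\chi(w)\cdot\nabla u_s(w)\,ds.
\]
Average over $t_0$. Taking $\chi$ constant gives \eqref{w1}. Taking $\chi(z)=i(z-w)$ and using \eqref{rot} gives \eqref{w2}.
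\end{proof}

\subsection{A lower bound for the deficit}
\begin{lemma}\label{deficit}
Let $t\in[r,2r]$ and $\mu=\mu_{\xi,t}$. The deficit accumulated down to time $2H$ satisfies $\E_0\bE_\mu\cD\ge b^3r/C$.
\end{lemma}
\begin{proof}
Choose axes so that $\bn(\xi)=i$, and set $s=t-2H$. Fix $\theta\in(0,1]$ and a smooth increasing function $\varphi$ which is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Write the displacement of the walk as $Y+Z$, where, summing over jumps $x\to y$,
\[
Y=\sum(y-x)\,\varphi(|y-x|/\theta r).
\]

\emph{The short jumps.} The jumps of length at most $\hat r_0$ have lateral sum $bs-\cD$, up to a martingale of variance $\prec r\hat r_0$ and end effects of mean $o(r)$. By Lemmas \ref{crude} and \ref{long}, the other lateral contributions to $Z$ have, in each slab, conditional mean $O(r_0R^{-\nu})$ and second moment at most $C\theta rr_0$.

By (F), the radial increments of all jumps sum to $-s$, and those of the jumps longer than $\theta r$ have absolute sum zero, up to errors of mean $o(r)$. The turning of the radial direction costs $\prec r^2/R$. Hence
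\[
\bE_\mu|Z-(b-i)s|\le2\bE_\mu\cD+C\sqrt\theta\,r+o(r).
\]
By \eqref{w1}, $\E_0\bE_\mu[i(b-i)s\cdot\bp(X)]=bs+o(r)$. So \eqref{w2}, \eqref{pb} and \eqref{mu} give
\begin{equation}\label{key}
br\le C\,\E_0\bE_\mu\cD+C\sqrt\theta\,r+\big|\E_0\bE_\mu[iY\cdot\bp(X)]\big|+o(r).
\end{equation}

\emph{The long jumps.} By the martingale property of $\bp$,
\[
\bE_\mu[iY\cdot\bp(X)]=\bE_\mu\sum\varphi(|y-x|/\theta r)\,i(y-x)\cdot\bp(y).
\]
Divide the time into intervals $J$ of duration $H$, and let $\xi_J$ be the position of the walk on entering $J$. Argue as in Lemma \ref{long}, stopping the walk in $J$ when it has moved by $\sqrt{Hr}$. This shows that the last expression is $\sum_J\bE_\mu A_J(\xi_J)+o(r)$, where
\begin{gather*}
A_J(\xi')=\sum_{T_y\in J}c_y\,\mathbf h(\xi',\xi_y)\cdot\bp(y),\\
\mathbf h(\xi',\xi'')=k(\xi''-\xi')\,\varphi([\xi''-\xi']/\theta r)\,i\vr_0(\bn(\xi'')-\bn(\xi')).
\end{gather*}
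By \eqref{pb} and \eqref{kc}, we have $|A_J|\le CH\log R$ and $|A_J^{(j)}|\le CH(\theta r)^{-j}$ for $j=1,2,3$. Let $s_J$ be the duration from $t$ back to $J$. Then \eqref{cau} and \eqref{mu} give
\[
|\bE_\mu A_J(\xi_J)-P_{s_J}A_J(\xi+bs_J)|\le\frac{CH}{\theta r}\,\bE_\mu\cD+o(H).
\]

The second term on the left averages $A_J$ against a deterministic kernel, so we can compute its expectation. Integrate \eqref{w1} against $\mathbf h(\xi',\cdot)$, and use \eqref{mu} and the fact that $\mathbf h$ varies on scales much larger than $H$. We find, for each fixed $\xi'$,
\[
\E_0A_J(\xi')=H\int\mathbf h(\xi',\xi'')\cdot\bn(\xi'')\,d\xi''+o(H).
\]
The integrand is odd in $\xi''-\xi'$, so the integral vanishes.

There are $O(r/H)$ intervals $J$. So \eqref{key} becomes
\[
br\le C\theta^{-1}\E_0\bE_\mu\cD+C\sqrt\theta\,r+o(r).
\]
Choose $\sqrt\theta=b/2C$.
\end{proof}

\subsection{Improvement of the drift bound}
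\begin{proposition}\label{zero}
Every $b>0$ is admissible.
\end{proposition}
\begin{proof}
It suffices to show that, if $b\le C_*$ is admissible, then so is $b-b^{15}/C$.

Divide time into blocks of duration $2r$. For a block, relabelled as $[0,2r]$, and for a lateral position $\xi$, set
\[
Z=r^{-3}\sum_{|\xi_y-\xi|\le r,\ T_y\in[r,2r]}c_y\,\bE_y\cD,
\]
where the deficit is accumulated within the block. Then $Z$ is determined by the end of the block, and $0\le Z\le C$. On integrating Lemma \ref{deficit} over position and time and using \eqref{mu}, we get $\E_0Z\ge b^3/C$. We modify $Z$, off an event of overwhelming probability, so that these bounds hold surely.

Group the blocks into periods of $M$ blocks, and divide the circle into arcs of length about $Mr$. A period and an arc form a \emph{cell}. By \eqref{exit}, there is $C_1$, independent of $M$, such that a walk entering a cell stays within $C_1Mr$ of the centre of the arc throughout the period, with probability at least $1/2$.

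Take $\xi$ at distance $2C_1Mr$ from that centre. Call the cell good if the average of the corresponding $M$ variables $Z$ is at least $b^3/2C$. By Azuma's inequality, given the earlier periods, a cell is bad with probability at most $e^{-m}$, where $m=b^6M/C$.

Suppose the walk enters a good cell, and let $y$ be a particle appearing in one of the $M$ sums. By \eqref{ka}, the walk first exceeds distance $C_1Mr$ by a jump to $y$ with probability at least $(c_y-R^{-\nu})/(CM^2r^2)$. These events are disjoint. Hence the expected deficit in the period is at least $b^3r/(CM)$.

It remains to show that the walk cannot avoid good cells. A time interval of duration $R^\alpha$ contains $N\sim r/2M$ periods. For a fixed sequence of arcs $i_1,\dots,i_N$, the number $B$ of bad cells satisfies $\E e^{mB}\le2^N$. Multiply by $\prod_j\frac14(1+|i_{j+1}-i_j|)^{-2}$, sum over sequences and apply Markov's inequality. We find that w.o.p., for all sequences,
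\[
mB\le CN+2\sum_j\log(1+|i_{j+1}-i_j|).
\]
For the sequence followed by the walk, the right side has $\bE$-mean at most $CN$, by \eqref{exit}. So, with $M=C/b^6$, at least half of the cells entered are good on average.

Therefore $\bE\cD\ge b^{15}R^\alpha/C$, for every starting point. By Lemma \ref{long},
\[
V_{R^\alpha}=bR^\alpha-\bE\cD+o(R^\alpha).
\]
This gives the required upper bound on $V_{R^\alpha}$. The lower bound follows because the law of the process is invariant under reflection.
\end{proof}

\section{Convergence to a disk for $\eta<1$}\label{secdisk}
\subsection{The influence of one particle}
\begin{proposition}\label{infl}
For all particles $x$ and $y$, the dual walk from $(x,T_x)$ visits $y$ with probability $\prec1/(1+|x-y|)$.
\end{proposition}
\begin{proof}
Fix a small $\alpha>0$. Set $\gamma=1-\alpha$ and $\psi(\ell)=(\ell\wedge R^{1-\alpha})^{-\gamma}$. Measure $\xi$ from $y$, and let $s$ be $R^\alpha$ plus the duration since $T_y$. Let $h$ be the probability of visiting $y$, as a function of the starting point, with $h=1$ at $y$ itself. Set
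\[
A=\sup h/\psi(s+|\xi|)<\infty.
\]
Constants in this proof may depend on $\alpha$.

Suppose that $s\le R^{1-\alpha}$ and $|\xi|\ge s$. To visit $y$, the walk must first move laterally by $|\xi|/2$. By \eqref{exit}, this has probability at most $Cs/|\xi|$. If it is then at lateral distance at least $|\xi|/4$ from $y$, we have $h\le CA\psi(|\xi|)$. Otherwise it has made a jump of length at least $|\xi|/C$. By \eqref{ka} and \eqref{kc}, these jumps contribute at most $CAs|\xi|^{-2}\int_0^{|\xi|}\psi$. Hence, for all $\xi$ and all $s\le R^{1-\alpha}$,
\begin{equation}\label{tail}
h\le CA\,\psi(s+|\xi|)\,\frac s{s+|\xi|}.
\end{equation}
Choose $N$ so that this gives $h\le\frac12A\psi(s+|\xi|)$ whenever $|\xi|\ge Ns$.

Now suppose that $|\xi|\le Ns$ and $MR^\alpha\le s\le R^{1-\alpha}$, where $M$ is a large constant. Run the walk until $s$ has decreased to $s'=s/M$. At that time, \eqref{tail} gives
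\[
h\le CA\big((s')^{-\gamma}f(\xi)+\psi(s)/M\big),\qquad f(\xi)=(1+[\xi]^2/s'^2)^{-(1+\gamma)/2}.
\]
By Proposition \ref{zero}, $b=M^{-2}$ is admissible. Apply \eqref{cau} with $r_0=R^{\alpha/2}$, using $\cD\le2bs$, to get
\[
\bE f\le C/M+CbM+o(1)\le C/M.
\]
So at the starting point $h\le CAM^{\gamma-1}\psi(s)$. For large $M$ this is at most $\frac12A\psi(s+|\xi|)$. The same bound follows for $s>R^{1-\alpha}$ by the Markov property.

At the remaining points $s+|\xi|\le CR^\alpha$. Hence $A\le\max\{A/2,CR^\alpha\}$, so $A\le CR^\alpha$. Since $1+|x-y|\le C(s+|\xi|)$, we obtain $h\le CR^{3\alpha}/(1+|x-y|)$.
\end{proof}

\subsection{Concentration of covering times}
\begin{proposition}\label{conc}
For $R\le|z|\le2\Lambda R$, we have $T(z)-\E T(z)\prec1$.
\end{proposition}
\begin{proof}
Let $U(K)$ be the expected time to cover $z$ starting from $K$, and set
\[
\phi_t(x)=U(K_t)-U(K_t\cup B_x)\ge0.
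\]
The process $t+U(K_t)$, stopped at $T(z)$, is a martingale. So, writing $\tilde N$ for the compensated measure of attachments,
\begin{equation}\label{mart}
\int\lambda_t\phi_t\,dx=1\quad\text{for }t<T(z),\qquad T(z)-\E T(z)=-\iint\phi_{t-}(x)\,\tilde N(dx,dt).
\end{equation}

In the clock construction, insert $B_x$ at a time $s\ge t$. By \eqref{lin}, the derivative of $T(z)$ in $s$ is the probability that the dual walk from the particle covering $z$ visits $x$. Let $h_s(x)$ be the conditional expectation of this probability, given the past and an attachment at $(x,s)$. It vanishes unless $x\in\Gamma_s$ and $s\le T(z)$. Writing $\E_t$ for expectation given the past at time $t$, we obtain
\[
\phi_t(x)=\E_t\int_t^\infty h_s(x)\,ds.
\]
Fix $\ve>0$ and put $q(x)=R^\ve/(1+|x-z|)$. Then $\phi_t\le R^\ve q+e_t$, where
\[
e_t=\E_t\int_t^\infty\big(h_s1_{\{s>t+R^\ve\}}+(h_s-q)_+\big)\,ds.
\]

Call a particle $y$ exceptional if it was on the front for longer than $R^\ve$, or if it is visited with probability greater than $q(y)$. Since $\lambda_t\le\lambda_s$, the compensation formula gives
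\[
\E\iint\lambda_te_t\,dx\,dt\le2\,\E\sum_{T_y\le T(z)}T_y1_{\{y\text{ exceptional}\}}.
\]
By (F) and Proposition \ref{infl}, the sum vanishes w.o.p. So its mean is smaller than any power of $R$, and we may replace $\phi_t$ by $\phi_t\wedge R^\ve q$ in the stochastic integral.

The resulting martingale has jumps at most $R^{2\ve}$. By \eqref{mart} and (F), its predictable quadratic variation is at most
\[
R^{2\ve}\int_0^{T(z)}\frac{dt}{1+\operatorname{dist}(z,\Gamma_t)}\prec R^{2\ve}.
\]
Since $\ve$ is arbitrary, Freedman's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The mean $\E T(z)$ depends only on $|z|$. By (F), the covering times of points within distance $2$ differ by $O_\prec(1)$. So a union bound over unit nets on the circles of integer radius shows that $T(z')-T(z'')\prec1$ whenever $|z'|=|z''|\le\Lambda R$.

Suppose that $z\in K_t$ and $z'\notin K_t$, with $|z'|<|z|\le\Lambda R$. Let $z''$ be the point on the ray through $z$ with $|z''|=|z'|$. Then
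\[
T(z)-T(z'')\le T(z')-T(z'')\prec1.
\]
By (F), the front advances by at most $O_\prec(1)$ in this time. Hence $|z|-|z'|\prec1$.
\end{proof}

\section{Roughness for $\eta=1$}\label{seceden}
\begin{proof}[Proof of Theorem \ref{eden}]
For $\beta=0$ the process is a first-passage model. Take Poisson points $(x,y,\tau)$ with intensity $v^{-1}a(y)\,dx\,dy\,d\tau$, and add $B_{x+y}$ at time $T(x)+\tau$. Then $T(z)$ is the least value of $\sum\tau_j$ over chains from $K_0$ to $z$ with $x_{j+1}\in B_{x_j+y_j}$.

Set $D=CR^{1-\nu_1}$ and $z=2R$. Apply Proposition \ref{shape} to $K_0$ and to its translates by lattice points of $B(0,10R)$. It follows that w.o.p.\ $T(z)=R+O(D)$, and that every chain from a point $x\in B(0,3R)$ to $z$ costs at least $|x-z|-2D$. So the optimal chain to $z$ lies in
\[
S=\{x:(|x|-R)_++|x-z|\le R+5D\}.
\]
Similarly, the optimal chain to $-z$ lies in $-S$. These sets are disjoint, and $S$ has area $O(R^{2-\nu_1/2})$.

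Set $\epsilon=R^{\nu_1/5-1}$ and fix $k$. For $0\le j\le k$, define $T_j$ by dividing $\tau$ by $(1+\epsilon)^j$ whenever $x\in S$. Once $x$ is covered, so is $B(x,2)$ after a time of bounded mean. Hence, by Girsanov's formula, the laws of the attachments which change the cluster have relative entropy $O(k^2\epsilon^2|S|)=o(1)$. In particular, with probability $1-o(1)$, the optimal chains are confined as above for all $j\le k$.

On that event $T_{j+1}(z)\le T_j(z)/(1+\epsilon)$ and $T_{j+1}(-z)=T_j(-z)$. So at most one $j$ satisfies $|T_j(z)-T_j(-z)|\le\epsilon R/5$. Therefore
\[
\PP(|T(z)-T(-z)|\le\epsilon R/5)\le1/k+o(1),
\]
and this probability tends to $0$, as $k$ was arbitrary.

By the covering bound in Appendix \ref{appA}, w.o.p.\ a point at distance $\ell$ from the cluster is covered within time $(1+\ell)\log^2R$. So, when the first of the points $\pm z$ is covered, the other is at distance at least $R^{\nu_1/6}$ from the cluster, with probability tending to $1$.
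\end{proof}

\appendix
\section{The speed of a flat front}\label{appA}
We note first a \emph{covering bound}. If $z$ is within distance $2$ of the cluster and $g\le\bar g$ on $B(z,10)$, then $B(z,3)$ is covered within a time having exponential tails on the scale $C\bar g^\beta$. Indeed, a bounded number of attachments suffice, each in a prescribed small disk on which $a_K\ge1/C$.

Let $h$ be large and set $N=h^{50}$. The \emph{flat process} grows on the cylinder $\C/N\mathbb Z$ from $K_0=\{\im z\le0\}$. Its potential $u_K$ is harmonic off $K$, vanishes on $K$ and is asymptotic to $\im z$ at infinity. Until $v$ is defined, we omit the factor $v^{-1}$ from the rates.

\subsection{Local comparison}
\begin{lemma}\label{comp}
Fix $C_0$ and let $Q=B(0,N/3)$. Let $K$ and $K'$ be two growth processes whose potentials $u$ and $u'$ are adapted positive multiples of their Green functions, with $K_0\cap Q\sse K_0'$. They can be coupled so that, w.o.p.\ in $h$, we have $K_t\cap B(0,N/5)\sse K'_t$ for all $t\le C_0h$ up to which the following hold:
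\begin{gather*}
K_t\cap Q\sse\{\im z\le C_0h\},\qquad K'_t\supseteq Q\cap\{\im z\le-C_0h\},\qquad\int_{Q^c}|z|^{-5}u_t'\le h^{-10},\\
u_t\ge(1+1/h)(\im z-C_0h)\quad\text{and}\quad u'_t\le(\im z+C_0h)_+\quad\text{on }Q.
\end{gather*}
\end{lemma}
\begin{proof}
Use thinning, with the same noise in $Q$. Set $\ell=h^{10}$, and suppose that inclusion holds in $Q\cap\{|\re z|\le w\}$, where initially $w=N/4$.

Let $|\re x|\le w-\ell$ and $|\im x|\le C_0h+1$. The function $f=u'-u/(1+1/h)$ is at most $2C_0h$ on $Q$. In $B(x,\ell)$ it is subharmonic off $K'$ and non-positive on $K'$. By the cone estimate, $f(z)\le Ch(h+|z-x|)/\ell$ on $Q$. Hence
\[
\rho*u'(x)\le\frac{\rho*u(x)}{1+1/h}+Ch^{-8}\le\rho*u(x),
\]
because $\rho*u(x)\ge h^{-2}/C$. So an attachment to $K$ at $x$ is also made to $K'$. Attachments below the strip cannot break the inclusion.

Whenever $K$ has an attachment in the strip with $w-\ell\le|\re x|\le w+1$, decrease $w$ by $\ell+2$. Such attachments occur at rate at most $Ch^5\ell$. So w.o.p.\ $w$ decreases by at most $Ch^6\ell^2\ll N$ in total.
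\end{proof}

\begin{proposition}\label{speed}
There are $v\in(0,\infty)$ and $\nu_0>0$ such that, for each $C_0$, w.o.p.\ the flat process satisfies, for all $t\le C_0h$,
\[
\{\im z\le vt-h^{1-\nu_0}\}\sse K_t\sse\{\im z\le vt+h^{1-\nu_0}\}.
\]
\end{proposition}
\begin{proof}
\emph{Linear bounds.} If $\{\im z\le y\}$ is covered, then $g\le C$ near height $y$. So, by the covering bound applied layer by layer, $\{\im z\le Ch\}$ is covered in time $\prec h$.

For an upper bound, set $\Xi=\int_Ke^{\im z}dz$, integrated over one period. If $a_K(x)>0$, set
\[
d=\sup_{z\in K}\big(\im(z-x)-|\re(z-x)|^{1/2}\big)\ge-2.
\]
Comparison with a translate of $\im z-2\re\sqrt{1-iz}$ gives $g(x)\ge(3+d)^{-5}/C$. A point achieving the supremum lies in a unit disk contained in $K$. Therefore
\[
e^{\im x}\lambda_K(x)\le C\int_Ke^{\im z}F(z-x)\,dz,\quad F(w)=e^{-\im w}(7+\im w)^{10}1_{\{\im w\ge|\re w|^{1/2}-6\}}.
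\]
Since $F$ is integrable, we get $\E\Xi_t\le Ne^{Ct}$. So w.o.p.\ the height at time $t$ is at most $Ct+\log^2h$.

\emph{Concentration.} Let $0\le\im z\le Ch$, and use \eqref{mart}. By monotonicity, $\phi_t(x)$ is at most the expected time to cover $B_x$. Until time $T(z)$ the height is $\prec h$. So Beurling's estimate gives $g\prec h^{1/2}$ near the cluster, and hence $\phi\prec h^{\beta/2}$. Freedman's inequality gives
\[
T(z)-m(\im z)\prec h^{1/2+\beta/4},\qquad m(y)=\E T(iy).
\]
Since $\beta<2$, this is at most $E=h^{1-\nu}$. The covering bound makes the estimate uniform in $z$.

\emph{The mean.} By connectedness, $m$ is increasing up to errors $O(E)$. So w.o.p.\ the cluster is contained in $\{\im z\le y\}$ at time $m(y)-CE$, and contains this set at time $m(y)+CE$. Monotonicity and the Markov property give
\[
m(y+y')=m(y)+m(y')+O(E).
\]
By repeated halving and binary expansion, $m(y)=\mu_hy+O(E\log h)$ on $[0,Ch]$, for some $\mu_h$.

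Apply Lemma \ref{comp}, in both directions, to the flat processes with parameters $h$ and $h'\in[h,2h]$. Here we multiply the potential of the lower process by $1+1/h$, which is only a change of time. We get $|\mu_h-\mu_{h'}|\le Ch^{-\nu}$. So $\mu_h$ converges at a polynomial rate to a finite limit $1/v$. This limit is positive by the upper bound on the height.
\end{proof}

\subsection{Barriers}
We now include the factor $v^{-1}$, so the flat process has unit speed. Given a frame and a length $Y$, define the flux
\[
q(u)=Y^{-4}\int u(z)(\im z)_+\vartheta(|z|/Y)\,dz.
\]
Here $\vartheta\ge0$ is smooth, supported in $(1/8,1/4)$ and normalized so that $q(\im z)=1$. Fix $C_0$. Call a time $t$ \emph{regular} if $q(u_t)\ge1/C_0$ and $u_t(z)\le C_0(Y+|z|^2/Y)$ for all $z$. Set $h=Y^{1/200}$, so that $N=Y^{1/4}$. For $h^{-\nu_0}\le\sigma\le1/C$, set
\[
\Pi_\pm(y)=\{z\in B(0,Y):\im z\le y\pm\sigma(\re z)^2/Y\},\qquad\tau=\int_s^tq(u_{s'})^{-\beta}ds'.
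\]

\begin{lemma}\label{barrier}
Fix $\ve>0$. W.o.p.\ in $n$, the following hold for all $Y\in[n^\ve,Cn]$, all $\sigma$ as above, all axes, all origins and integer times $s$ in a range of polynomial size, and all $t\in[s,s+h]$.
\begin{itemize}
\item[\rm(a)] Suppose that $0\in K_t$, that $K_t\cap B(0,Y)\sse\Pi_+(0)$ and that $t$ is regular. Then $K_s$ has a point $z$ with $|z|\le N$. If all times in $[s,t]$ are regular, we may take $\im z\ge-\tau-C\sigma h$.
\item[\rm(b)] If $0$ is not an interior point of $K_t$, and all times in $[s,t]$ are regular, then $K_s$ does not contain $\Pi_-(-\tau+C\sigma h)$.
\end{itemize}
\end{lemma}
\begin{proof}
The argument tolerates errors of order one in the hypotheses. So, using a polynomial net, we may fix the frame, $Y$, $\sigma$ and $s$.

Let $f\ge0$ be defined on the upper half-disk of radius $Y/2$. By the Poisson formula for half-disks, averaged over the radius, we have $f(z)\ge(1-C|z|/Y)q(f)\im z$ if $f$ is harmonic. If instead $f$ is subharmonic and vanishes on the diameter, we have $f(z)\le(1+C|z|/Y)q(f)\im z$ for $|z|\le Y/16$.

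For (a), take $f(z)=u(z+i+2i\sigma z^2/Y)$. At regular times, a change of variables gives $q(f)=q(u)+O(\sigma)$. So
\[
u\ge(1-C\sigma)\,q(u)\,(\im z-C)\quad\text{on }Q.
\]
Divide the potential by $(1-2C\sigma)q(u)$. This changes the elapsed time to $\tau+O(\sigma h)$. Lemma \ref{comp} now compares our process with the flat process started from $\{\im z\le-j\}$, for each integer $j\le Ch$. If $K_s\cap Q$ lay below height $-\tau-C\sigma h$, then by Proposition \ref{speed} the origin would not be covered at time $t$. If only $t$ is regular, use $u_{s'}\ge u_t\ge(\im z-C)/2C_0$ and a constant change of time.

For (b), suppose that $K_s\supseteq\Pi_-(-j)$, and take $f(z)=u(z-ij-2i\sigma z^2/Y)$. Then $u\le(1+C\sigma)q(u)(\im z+j+1)_+$ on $Q$, and $u\le C(h+|z|+|z|^2/Y)$ everywhere. So Lemma \ref{comp} applies with the flat process as the lower one. The origin is therefore interior to $K_t$ if $\tau\ge j+C\sigma h$.
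\end{proof}

We will use the following \emph{no-crossing principle}. Consider a smooth moving curve of curvature at most $\sigma/Y$, which starts at distance greater than $2N$ from the front. Suppose that the times within $h$ of a first crossing are regular for the tangent frame there. If the normal speed of the curve exceeds $q^{-\beta}+C\sigma$, then the cluster cannot overtake it. If the speed is less than $q^{-\beta}-C\sigma$, then the curve cannot reach an uncovered point.

To see this, note that at a first crossing the overshoot is at most $2$. Apply the lemma at the point of greatest overshoot, with $t-s\in[h-1,h]$. It produces a crossing at time $s$. Crossings in the first $h$ units of time are excluded by the initial distance and the first assertion of (a).

\begin{proof}[Proof of Proposition \ref{shape}]
Set $\nu_1=\nu_0/500$. Use the circles of radii $\vr(t)\pm D$, where $D=(R^\ve+t)^{1-\nu_1}e^{C_2t/R}$. At a first crossing, take $Y=C_1D$ and $\sigma=h^{-\nu_0}+CY/R$.

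Up to that time, $u$ lies between the potentials of the two disks, apart from the overshoot. So the preceding times are regular if $C_1$ is large. Moreover, $q\ge(1-C\sigma)R/\vr$ at the outer circle, and $q\le(1+C\sigma)R/\vr$ at the inner circle. For large $C_2$ we have $dD/dt>C\sigma$, so neither circle can be crossed.
\end{proof}

\section{Proof of Proposition \ref{flat}}\label{appB}
We work on $\cE(r)$ and on the event of Lemma \ref{barrier}. Set
\[
\kappa=d^{-20\delta},\qquad\gamma=1/\log r,\qquad\ell=\sqrt{\Delta r}.
\]
Then $\Delta/\ell=\ell/r\le\kappa^{5/2}$. Since $\delta$ is small, $\sigma=C\kappa^2$ is allowed in Lemma \ref{barrier} for all $Y\ge d$.

Suppose that, in $B(p,\ell)$, the boundary of $K$ satisfies
\begin{equation}\label{cone}
|\im(z-p)|\le C(D+\kappa|z-p|),
\end{equation}
with $K$ on the lower side. Sum the cone estimate over dyadic annuli. This shows that the harmonic function off $K$ with boundary values $D+|z-p|$ is at most $C(D+|z-p|)\log r$. On $\partial B(p,\ell)$ the potential is controlled by $\cE(r)$. So we deduce
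\begin{equation}\label{green}
|u(z)-(\im(z-p))_+|\le C(D+\kappa|z-p|\log r).
\end{equation}
By $\cE(r)$, this bound extends to $B(0,L)$. It implies regularity at $p$ for $Y=C_1D$, with $C_1$ large, and for axes tilted by $O(\kappa)$.

\subsection{Modulus of continuity in space}
Fix $|x_0|\le L/2$ and define
\begin{gather*}
D(x,x',t)=d+\kappa^2(-t-3r/4)_++\frac{(x-x_0)^2+(x'-x_0)^2}r,\\
\omega=(D^2+\kappa^2(x-x')^2)^{(1-\gamma)/2},\qquad\Psi_t(z,z')=\im(z-z')-\omega(\re z,\re z',t).
\end{gather*}
Note that $\omega\asymp D+\kappa|x-x'|$. We claim that $\Psi_t<0$ for all $z\in K_t$ and $z'\in\overline{K_t^c}$ in $B(0,L)$.

Suppose that $t$ is the first time at which this fails. Let $(p,p')$ maximize $\Psi_t$; the maximum lies in $[0,3]$. From now on, $D$ and $\omega$ denote the values at this pair. Since $\omega\le2\Delta$, we have $t\ge-4r/5$, and both points are within lateral distance $C\ell$ of $x_0$. In that range the function $D$ has spatial derivatives $O(\kappa^{5/2})$. Near $(p,p')$, the function $\omega$ has gradient $O(\kappa)$ and Hessian $O(\kappa^2/D)$.

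Take $Y=C_1D$, and use the frames at $p$ and $p'$ tangent to the level curves of $\Psi_t$. Let $s$ be an integer with $t-s\in[h-1,h]$. The bound $\Psi_t\le3$ gives \eqref{cone} at time $t$. So, by Lemma \ref{barrier}(a), $K_s$ meets $B(p,N)$. Using $\Psi\le3$ again, we see that \eqref{cone} holds about both $p$ and $p'$ throughout $[s,t]$. Hence all these times are regular for both frames.

We next show that, throughout $[s,t]$, the fluxes $q$ at $p$ and $q'$ at $p'$ satisfy
\begin{equation}\label{gain}
q-q'\ge\gamma\kappa/C.
\end{equation}
Set $e=p-p'$. If $z\in K\cap B(p,\ell)$, then the bound on $\Psi$ shows that $z-e$ is within distance $C\kappa^{5/2}(D+|z-p|)$ of $K$. By Beurling's estimate and \eqref{green},
\[
u(z-e)-u(z)\le C\kappa^{5/4}(D+|z-p|).
\]
By $\cE(r)$, this also holds on $\partial B(p,\ell)$. Let $E$ equal the right side on $K\cup\partial B(p,\ell)$ and be harmonic elsewhere. Then
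\[
f=u-u(\cdot-e)+E\ge0,\qquad E\le C\kappa^{5/4}(D+|z-p|)\log r,
\]
and $f$ is superharmonic off $K$.

Strict concavity gives a gain. Set $S=|e|+D$, and note that $\omega\ge\kappa S/C$. Since $2^{1-\gamma}\le2-\gamma$, the same argument applies to the vector $e'=2e-i\gamma\omega$. It gives
\[
u(z)-u(z-e')\ge-C\kappa^{5/4}(S+|z-p|)\log r.
\]
Let $z_1=p+iC_2S$, with $C_2$ large. By \eqref{green}, the vertical derivative of $u$ is at least $1/2$ near $z_1$. Apply the last inequality at $z=z_1-i\gamma\omega$ to get
\[
f(z_1)+f(z_1-e)\ge u(z_1)-u(z_1-2e)\ge\gamma\omega/4.
\]
By Harnack's inequality, $f\ge\gamma\omega/C$ on $B(z_1,S)$. Comparison in the cone above the front then gives $q(f)\ge\gamma\omega/(CS)\ge\gamma\kappa/C$. On the other hand, $q(E)\le C\kappa^{5/4}\log r$, and the axes of the two frames differ by $O(\kappa^{5/2})$. This proves \eqref{gain}.

The corresponding clocks therefore satisfy $\tau'-\tau\ge\gamma\kappa h/C$. Lemma \ref{barrier} gives a point $z\in K_s$ at depth at most $\tau+C\kappa^2h$ below $p$. It also gives a point $z'\notin K_s$ under the parabola at depth $\tau'-C\kappa^2h$ below $p'$. We choose the constant in $\sigma$ so that this parabola absorbs the Hessian of $\omega$. Taylor's formula gives
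\[
\Psi_s(z,z')\ge\Psi_t(p,p')+\tau'-\tau-C\kappa^2h>0.
\]
This contradiction proves the claim.

Now take $x_0=\re p$ for an arbitrary front point $p$. We conclude that \eqref{cone} and \eqref{green} hold with $D=d$, for all $t\ge-3r/4$. At distances greater than $\ell$ they follow from $\cE(r)$. This gives \eqref{mod2}, and \eqref{mod1} for $t=t'$.

\subsection{Modulus of continuity in time}
Set $Y=d/\kappa$. By \eqref{green}, frames tilted by $O(\kappa)$, with origin within $O(d)$ of the front, have $q=1+O(\kappa\log r)$. Given an integer $t_0$ and $z_0\in\Gamma_{t_0}$, consider the curves
\[
\im(z-z_0)=(1\pm\sqrt\kappa)(t-t_0)\pm C_2\big(Y^2+\kappa^2(\re(z-z_0))^2\big)^{1/2},\qquad0\le t-t_0\le Y/\sqrt\kappa.
\]
If $C_2$ is large, the spatial modulus forces a first crossing to lie within lateral distance $CY/\kappa$ of $z_0$. The curves are $O(Y)$ apart there, so the preceding times are regular.

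At the upper curve, $q\ge1-C\kappa\log r$ at the preceding times, since $u$ decreases with time. At the lower curve, $q\le1+C\kappa\log r$, since the front was at most $Ch\le d$ below the crossing point. So the no-crossing principle applies to both curves.

On chaining these time intervals, we bound the left side of \eqref{mod1} by
\[
C\big(d/\kappa+\sqrt\kappa\,(|z-z'|+|t-t'|)\big).
\]
This completes the proof. (For $\beta=0$, the gain \eqref{gain} does not affect the clocks. Proposition \ref{flat} and property (F) are asserted and used only for $\beta>0$.)

\section{Proof of Lemma \ref{kernel}}\label{appC}
\emph{Upper bounds.} The function $f_y$ is bounded and harmonic off $K_{T_y}$. On the cluster it is $\prec1$, and it vanishes outside $B_y$.

Let $M(\ell)$ be the maximum of $f_y$ outside $B(y,\ell)$. By (F) and the cone estimate, $M(\ell)\le O_\prec(1/\ell)+C(\ell/L)M(L/20)$ in the local setting. Since $M$ is non-increasing, this gives $M(\ell)\prec1/\ell$. In the global setting, argue in the same way up to distance $R^{1-\ve}$ and use monotonicity beyond. A second use of the cone estimate, at the front point nearest to $w$, gives
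\begin{equation}\label{fb}
f_y(w)\prec\frac{1+u(w)}{(1+|w-y|)^2},\qquad u=u_{T_y}.
\end{equation}
For $|x-y|>2$, the factor $a_K(x)$ is unchanged, so
\begin{equation}\label{pf}
p(x,y)=1-\big(1+\rho*f_y(x)/g_{T_y}(x)\big)^{-\beta}.
\end{equation}
Since $1/g\prec1$, the first assertion of the lemma follows.

\emph{Proof of \eqref{kb}.} Set $H_1=n^{\alpha/10}$, and let $W$ be holomorphic with $\im W=u$. In the local setting, (F) and Cauchy's estimate give $W'=1+O(n^{-\nu})$ on $\{u\ge H_1\}$. In the coordinate $W-iH_1$, the function $f_y$ is the Poisson integral of its boundary values $\varphi$ in the window, up to an error $O_\prec(u/L^2)$. Put the origin of this coordinate above $y$. Then \eqref{fb} gives
\[
0\le\varphi(\theta)\prec H_1/(H_1+|\theta|)^2.
\]
Set $c_y=\int\varphi\prec1$ and $\ell=|w-y|$.

For $|\theta|\le H_1^2$, the Poisson kernel is $u(w)(1+O(n^{-\nu}))/(\pi\ell^2)$. The mass of $\varphi$ outside this range is $\prec1/H_1$. The range $H_1^2<|\theta|\le\ell/2$ contributes $\prec u(w)/(H_1\ell^2)$ to $f_y(w)$, and the range $|\theta|>\ell/2$ contributes $\prec H_1/\ell^2$. This proves \eqref{kb}.

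In the global setting, use the exterior conformal map and the Poisson kernel of the circle in the same way. The mean value property identifies $c_y$ with the stated increment of capacity. Below we use \eqref{kb} with $\alpha/10$ in place of $\alpha$.

\emph{Proof of \eqref{ka}.} Let $\ell=|x-y|\ge n^\alpha$ and $\ell_1=n^{\alpha/2}$. In $B(x,\ell_1)$, the function $f_y-c_yu/(\pi\ell^2)$ is harmonic off the cluster and vanishes on it. On $\partial B(x,\ell_1)$ it is $O(n^{-\nu}\ell_1/\ell^2)$: use \eqref{kb} where $u\ge n^{\alpha/10}$, and \eqref{fb} elsewhere. By the cone estimate, it is $\prec n^{-\nu}(1+|w-x|)/\ell^2$ at interior points $w$.

Now convolve with $\rho$. The exterior of the disk contributes $\prec\ell_1^{-2}\ell^{-2}$. So $\rho*f_y(x)=(c_y+O(n^{-\nu}))g(x)/(\pi\ell^2)$, and \eqref{pf} gives \eqref{ka}.

\emph{Proof of \eqref{kc}.} Set $H=n^{\alpha/2}$ and $m=n^{\nu'}$, where $\nu'$ is much smaller than the exponents obtained so far. Let $J$ have duration about $H/m$, and let $w$ be at height $H$ above the front. By (F),
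\[
\sum_{T_y\in J}f_y(w)=|J|(1+O(1/m)).
\]
Also by (F), the same sum is $O(|J|)$ throughout $B(w,mH/2)$.

The part of the sum due to particles further than $mH$ from $w$ is subharmonic in that disk, and it vanishes on the initial cluster. By the cone estimate, this part is $O(|J|/m)$ at $w$. For the other particles, \eqref{kb} gives
\[
f_y(w)=\frac{(c_y+O_\prec(1/m))\,H}{\pi(H^2+(\xi_w-\xi_y)^2)}.
\]
Integrate over $\xi_w\in I$, using \eqref{count} for the errors and the end effects. We get $\sum c_y=|I||J|(1+O_\prec(1/m))$. Longer time intervals follow by addition. \qed

\begin{thebibliography}{99}
\bibitem{AC} S. Armstrong and P. Cardaliaguet. Stochastic homogenization of quasilinear Hamilton--Jacobi equations and geometric motions. \emph{J. Eur. Math. Soc.} 20, 2018.
\bibitem{AG} A. Asselah and A. Gaudilli\`ere. From logarithmic to subdiffusive polynomial fluctuations for internal DLA and related growth models. \emph{Ann. Probab.} 41, 2013.
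\bibitem{Ch} S. Chatterjee. A general method for lower bounds on fluctuations of random variables. \emph{Ann. Probab.} 47, 2019.
\bibitem{De} M. Deijfen. Asymptotic shape in a continuum growth model. \emph{Adv. Appl. Probab.} 35, 2003.
\bibitem{DJ} A. Dembo and M. Junge. Diffusion-limited aggregation: boundary, vacancies and shape exclusion. arXiv:2610.37625.
\bibitem{FI} J. Fischer and J. Ingmanns. Quantitative homogenization of forced geometric motions through random fields of obstacles. arXiv:2603.12179.
\bibitem{Fr} D. Freedman. On tail probabilities for martingales. \emph{Ann. Probab.} 3, 1975.
\bibitem{GM} J. Garnett and D. Marshall. \emph{Harmonic Measure}. Cambridge University Press, 2005.
\bibitem{GO} A. Gloria and F. Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39, 2011.
\bibitem{HL} M. Hastings and L. Levitov. Laplacian growth as one-dimensional turbulence. \emph{Physica D} 116, 1998.
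\bibitem{IL} H. Ishii and P.-L. Lions. Viscosity solutions of fully nonlinear second-order elliptic partial differential equations. \emph{J. Differential Equations} 83, 1990.
\bibitem{JLS} D. Jerison, L. Levine and S. Sheffield. Logarithmic fluctuations for internal DLA. \emph{J. Amer. Math. Soc.} 25, 2012.
\bibitem{JST} F. Johansson Viklund, A. Sola and A. Turner. Small-particle limits in a regularized Laplacian random growth model. \emph{Comm. Math. Phys.} 334, 2015.
\bibitem{Ke} H. Kesten. On the speed of convergence in first-passage percolation. \emph{Ann. Appl. Probab.} 3, 1993.
\bibitem{KNV} A. Kiselev, F. Nazarov and A. Volberg. Global well-posedness for the critical 2D dissipative quasi-geostrophic equation. \emph{Invent. Math.} 167, 2007.
\bibitem{LS} I. Losev and S. Smirnov. How long are the arms in DBM? arXiv:2307.14931.
\bibitem{NS} A. Naddaf and T. Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.} 183, 1997.
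\bibitem{NP} C. Newman and M. Piza. Divergence of shape fluctuations in two dimensions. \emph{Ann. Probab.} 23, 1995.
\bibitem{NPW} L. Niemeyer, L. Pietronero and H. Wiesmann. Fractal dimension of dielectric breakdown. \emph{Phys. Rev. Lett.} 52, 1984.
\bibitem{NST1} J. Norris, V. Silvestri and A. Turner. Scaling limits for planar aggregation with subcritical fluctuations. arXiv:1902.01376.
\bibitem{NST2} J. Norris, V. Silvestri and A. Turner. Stability of regularized Hastings--Levitov aggregation in the subcritical regime. arXiv:2105.09185.
\bibitem{NT} J. Norris and A. Turner. Hastings--Levitov aggregation in the small-particle limit. \emph{Comm. Math. Phys.} 316, 2012.
\bibitem{Si} V. Silvestri. Fluctuation results for Hastings--Levitov planar growth. \emph{Probab. Theory Related Fields} 167, 2017.
\bibitem{STV} A. Sola, A. Turner and F. Viklund. One-dimensional scaling limits in a planar Laplacian random growth model. \emph{Comm. Math. Phys.} 371, 2019.
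\end{thebibliography}
\end{document}
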